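\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cZ}{{\mathcal Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Density of reducibility for multi-frequency cocycles]{Density of reducibility and generic Cantor spectrum for smooth multi-frequency quasi-periodic cocycles}
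\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a Diophantine translation of $\T^d$, $d\ge2$. We prove that every non-uniformly hyperbolic smooth $SL(2,\R)$ cocycle homotopic to a constant is a $C^\infty$ limit of cocycles that are smoothly conjugate to constant rotations. It follows that uniform hyperbolicity is $C^\infty$ dense in this homotopy class. For multi-frequency Schr\"odinger operators, with no restriction on the size of the potential, we deduce that a generic smooth potential has Cantor spectrum, and that Anderson localization holds only for a nowhere dense set of smooth potentials.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d=\R^d/\Z^d$. A vector $\alpha\in\R^d$ and a continuous map $A:\T^d\to SL(2,\R)$ define the quasi-periodic cocycle $(x,v)\mapsto(x+\alpha,A(x)v)$. Its iterates are given by $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$ and $A_{-n}(x)=A_n(x-n\alpha)^{-1}$, and its Lyapunov exponent is
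$$
L(A)=\lim_{n\to\infty}L_n(A),\qquad L_n(A)=\frac1n\int_{\T^d}\ln\|A_n(x)\|\,dx .
$$
The frequency $\alpha$ will be fixed and \emph{Diophantine}: for some $\kappa,\tau>0$,
$$
\|\langle n,\alpha\rangle\|_{\R/\Z}\ge\kappa|n|^{-\tau},\qquad n\in\Z^d\setminus\{0\}.
$$
The cocycle is \emph{uniformly hyperbolic} if $\|A_n(x)\|$ grows exponentially, uniformly in $x$. It is \emph{non-uniformly hyperbolic} if $L(A)>0$ but it is not uniformly hyperbolic. Two cocycles are \emph{$C^k$ conjugate} if $B(x)=C(x+\alpha)^{-1}A(x)C(x)$ with $C$ of class $C^k$, and a cocycle is \emph{reducible} if it is conjugate to a constant.

Much of the theory of these cocycles concerns two regimes. Near reducible cocycles KAM theory applies and gives almost reducibility and absolutely continuous spectrum \cite{E}. Cai, Chavaudret, You and Zhou \cite{CCYZ} showed that finitely many derivatives suffice for almost reducibility, and for the $1/2$-H\"older continuity of $L$ that comes with it. Non-uniform hyperbolicity is the regime of Anderson localization. In the analytic topology $L$ is continuous \cite{BJ,B}, so a non-uniformly hyperbolic cocycle stays away from cocycles with bounded iterates.

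One would like to know how much of the space of smooth cocycles lies outside the first regime. For one frequency, the large cosine-type potentials treated by Wang and Zhang \cite{WZ} show that non-uniformly hyperbolic cocycles can have stably positive exponent. We prove that with two or more frequencies the reducible regime comes arbitrarily close to every cocycle homotopic to a constant.

\begin{Theorem}\label{thm1}
Let $d\ge2$ and let $\alpha$ be Diophantine. If $A\in C^\infty(\T^d,SL(2,\R))$ is homotopic to a constant and non-uniformly hyperbolic, then $A$ is a $C^\infty$ limit of cocycles that are $C^\infty$ conjugate to constant rotations.
\end{Theorem}

\begin{Theorem}\label{thm2}
Let $d\ge2$ and let $\alpha$ be Diophantine. Uniformly hyperbolic cocycles are open and dense among the $C^\infty$ cocycles homotopic to a constant.
\end{Theorem}

The main examples are the Schr\"odinger cocycles
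$$
S^V_E(x)=S(E-V(x)),\qquad S(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix},
$$
which describe the eigenvalue equation of the operators
$$
(H_{V,x}u)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n
$$
on $\ell^2(\Z)$. The spectrum $\Sigma_V$ does not depend on $x$, and it consists of the energies $E$ for which $S_E^V$ is not uniformly hyperbolic. Let $\Sigma^{ac}_V$ be the almost sure absolutely continuous spectrum. We say that $V$ has \emph{Anderson localization} if $H_{V,x}$ has a basis of exponentially decaying eigenfunctions for almost every $x$. See \cite{DF} for the general theory.

\begin{Theorem}\label{thm3}
Let $d\ge2$ and let $\alpha$ be Diophantine. The following hold in $C^\infty(\T^d,\R)$.
\begin{enumerate}
\item For every $E$, the set $\{V:E\notin\Sigma_V\}$ is open and dense. For generic $V$, the spectrum is a Cantor set.
\item Let $E\in\Sigma_V$ and $L(S^V_E)>0$. Arbitrarily close to $V$ there is a nonempty open set $\mathcal O$, and there is an arbitrarily short open interval $I\ni E$, with the following property. For all $W\in\mathcal O$ we have $\Sigma_W\cap I\neq\emptyset$, and the spectrum of $H_{W,x}$ in $I$ is purely absolutely continuous for almost every $x$.
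\item The potentials with Anderson localization form a nowhere dense set. For generic $V$, every $E\in\Sigma_V$ with $L(S_E^V)>0$ belongs to the closed set $\Sigma_V^{ac}$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Theorem \ref{thm1} fails for $d=1$ and in the analytic topology, by the results quoted above. The homotopy assumption is necessary, since reducible cocycles are homotopic to constants. Theorems \ref{thm2} and \ref{thm3}(1) imply the same statements in $C^k$ for every finite $k$.
\end{Remark}

\begin{Remark}
The word generic refers to Baire category, with $\alpha$ fixed. The gaps and the absolutely continuous spectrum that we produce are extremely small, and we make no claim about potentials that are typical in a measure-theoretic sense.
\end{Remark}

We now review earlier work. Avila, Bochi and Damanik \cite{ABD} proved density of uniform hyperbolicity and generic Cantor spectrum in the $C^0$ topology. For smooth multi-frequency potentials, generic Cantor spectrum was known when the potential is small \cite{E,CG}. For large potentials the opposite behaviour was expected. Chulaevsky and Sinai \cite{CS} argued that large smooth two-frequency potentials should generically have localization and no spectral gaps. In the analytic category, localization at large coupling is due to Bourgain and Goldstein \cite{BG}, with an extension to Gevrey potentials by Klein \cite{K}. Goldstein, Schlag and Voda \cite{GSV} proved that the spectrum is an interval for generic large analytic potentials. Theorem \ref{thm3} shows that at a fixed Diophantine frequency neither property holds on any open set of smooth potentials.

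Theorem \ref{thm1} is also related to the discontinuity of $L$. Bochi \cite{Bo}, following Ma\~n\'e, approximated every non-uniformly hyperbolic cocycle in $C^0$ by cocycles with zero exponent. In smooth topologies, Wang and You \cite{WY1,WY2} constructed particular one-frequency cocycles at which $L$ is discontinuous, and even ones that are limits of cocycles with zero exponent. Gevrey examples are given in \cite{GWYZ}, and discontinuity in the energy in \cite{XZ}. Theorem \ref{thm1} applies to all non-uniformly hyperbolic cocycles homotopic to a constant, and it gives reducibility. This is essential for the applications: a vanishing exponent at one energy yields neither a gap nor absolutely continuous spectrum.

Let us describe the proof. Call $x$ a tangency if the stable and unstable directions coincide at $x$. The first part (Sections \ref{s3} and \ref{s4}) creates a tangency of arbitrarily high order. A trace identity, in which the homotopy assumption enters, gives tangencies whose gradients have $0$ in their convex hull. Placing one tangency on the orbit of another changes the jet of the latter in a controlled way. When $d\ge2$ there are enough tangencies to cancel a whole jet. Raising the order of a tangency by using up other tangencies is an idea from the work of Gonchenko, Shilnikov and Turaev \cite{GST} on homoclinic bifurcations; see \cite{M} for higher corank. The random perturbations that we use to remove resonances are of the kind used by Chan \cite{Ch} and Chulaevsky \cite{Chu}.

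The second part (Section \ref{s5}) leads to reducibility. Near a tangency of high order, a $C^r$ small perturbation can send the unstable direction exactly to the stable one. This is the cancellation used in \cite{Bo,WY1}. Our observation is that after the cancellation, a further exponentially small perturbation has an effect of order one. Three consecutive cancellations therefore produce an essentially arbitrary matrix. The orbit segments on which this fails, because of a resonance or a cutoff, are rare. We undo their effect on a point of the hyperbolic plane exactly, by a feedback rule with finite memory. The result is an invariant conformal structure.

\section{Preliminaries}

We may assume $\tau>d$. Fix an integer $r\ge1$ and put
$$
\nu=\lceil\tau\rceil+2d+2,\qquad K=(8\nu^3+1)r+1 .
$$
Cocycles are of class $C^K$ unless otherwise stated, $\|\cdot\|_k$ is the $C^k$ norm, and $j^kf(x)$ is the Taylor polynomial of degree $k$ of $f$ at $x$. Distances in $\R^d$ and $\T^d$ are taken in the maximum norm. We write $R_\theta$ for the rotation by the angle $\theta$, $D(a)=\operatorname{diag}(a,a^{-1})$ and $B^\theta=BR_\theta$. For an interval $I\subset\Z$, $B_I(x)$ is the ordered product of the matrices $B(x+n\alpha)$, $n\in I$. We call both $n$ and $x+n\alpha$ a \emph{site}.

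\subsection{Equidistribution and upper bounds}
For large $M$, each coordinate of $\alpha$ satisfies
\begin{equation}\label{sep}
\|n\alpha_l\|_{\R/\Z}\ge M^{-\nu},\qquad 0<|n|\le2M .
\end{equation}
For small $\delta$, all measurable $G\subset\T^d$, and all $x$ and $M$,
\begin{equation}\label{equi}
\#\{0\le n<M:\dist(x+n\alpha,G)<\delta\}\ge M\mes G-\delta^{-\nu}.
\end{equation}
To see this, mollify $1_G$ at scale $\delta$ and solve the cohomological equation; the error is at most $C\delta^{-(\nu-d-1)}$. The same bound shows that every orbit segment of length at least $\delta^{-\nu}$ meets every ball of radius $\delta$.

Let $\lambda=L(A)$ and $\gamma>0$. By unique ergodicity, $\|A_n\|_0<e^{(\lambda+\gamma/2)n}$ for some $n$ \cite{F}. This is an open condition. Hence all $B$ in a $C^K$ neighborhood of $A$ satisfy
\begin{equation}\label{upper}
\|B_n\|_K\le Ce^{(\lambda+\gamma)|n|},\qquad n\in\Z .
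\end{equation}

\subsection{Singular directions}
Directions are angles modulo $\pi$, and $e(w)=(\cos w,\sin w)$. A matrix $P\in SL(2,\R)$ with $\sigma=\|P\|>1$ can be written as
\begin{equation}\label{svd}
P=\pm R_uD(\sigma)R_{\pi/2-s}.
\end{equation}
Here $s=s(P)$ is the most contracted direction and $u=u(P)=s(P^{-1})$. For a direction $w\ne u$ and a vector $v$, \eqref{svd} gives
\begin{gather}
P^{-1}\cdot w=s+\arctan\big(\sigma^{-2}\cot(u-w)\big),\label{pull}\\
\det(e(s),v)=\pm\sigma^{-1}\langle e(u),Pv\rangle.\label{det}
\end{gather}
For a cocycle $B$ put
$$
s_n(x)=s(B_n(x)),\qquad u_n(x)=s(B_{-n}(x)),\qquad\varphi_n=u_n-s_n .
$$
If $\psi$ vanishes near the sites $x+j\alpha$, $0<|j|\le n$, then replacing $B$ by $BR_\psi$ replaces $\varphi_n$ by $\varphi_n+\psi$ near $x$. Thus we can add a polynomial $P$ to $j^K\varphi_n(x)$ by taking for $\psi$ the product of $P$ and a bump function of radius $\delta$ at $x$. We call this a \emph{correction of radius $\delta$}. It satisfies $\|\psi\|_0\le C|P|$ and $\|\psi\|_K\le C\delta^{-K}|P|$.

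We also record that every $G\in SL(2,\R)$ with $G_{22}\ne0$ equals
\begin{equation}\label{three}
S(t_3)S(t_2)S(t_1),\qquad t_2=-G_{22},\quad t_1=\frac{1+G_{21}}{t_2},\quad t_3=\frac{1-G_{12}}{t_2}.
\end{equation}

\subsection{Resonances}
Let $\cZ(B,x,I)$ be the set of $\theta\in\R$ such that an entry of $B^\theta_{I'}(x)$ vanishes for some nonempty interval $I'\subset I$. We say that $I$ is \emph{$\delta$-nonresonant} at $x$ if $\dist(0,\cZ(B,x,I))\ge\delta$, and \emph{$\delta$-resonant} otherwise. Nonresonance passes to subintervals.

\begin{Lemma}\label{res}
\begin{enumerate}
\item $\cZ(B,x,I)$ is $\pi$-periodic and has at most $4|I|^3$ points per period.
\item If the matrices at the sites of $I$ are changed by at most $t$, with $t$ small, then $\cZ$ moves by at most $Ct$ in the Hausdorff distance, where $C=C(\|B\|_0)$.
\item If $I$ is $\delta$-nonresonant and is partitioned into intervals $I_1,\dots,I_m$, then $\|B_I(x)\|\ge\prod_l\frac\delta4\|B_{I_l}(x)\|$.
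\end{enumerate}
\end{Lemma}

\begin{proof}
Let $F(\theta)$ be a lift of the direction of a column of $B^\theta_{I'}(x)$. It is strictly increasing and $F(\theta+\pi)=F(\theta)+\pi|I'|$. The column has a zero entry exactly when $F(\theta)\in\frac\pi2\Z$. This gives (1). After the change in (2), the new lift lies between $F(\theta-Ct)$ and $F(\theta+Ct)$, which gives (2).

For (3), let $P=B^\theta_{I_l}(x)$, and let $v$ be the image of $(1,0)$ under the product over the preceding intervals. Choose a coordinate vector $e$ with $|P^{-1}e|\ge\|P\|/\sqrt2$ at $\theta=0$. The angle $h(\theta)$ from $P^{-1}e$ to $v$ satisfies $h'\ge1$, and $h(\theta)\in\pi\Z$ implies $\theta\in\cZ$. So $\dist(h(0),\pi\Z)\ge\delta$. At $\theta=0$ we obtain $|Pv|\ge|\det(v,P^{-1}e)|\ge\frac\delta4\|P\||v|$.
\end{proof}

For large $M$ fix a smooth partition of unity $(b_q)$ on $\T^d$ with bounded overlap, with supports of diameter less than $M^{-\nu}$, and with $\|b_q\|_K\le CM^{\nu K}$. Let
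$$
\Theta_M=\sum_q\omega_qb_q,
$$
where the $\omega_q$ are independent and uniform in $[0,1]$. By \eqref{sep}, different sites $x+n\alpha$, $|n|\le M$, involve disjoint sets of variables. The following is a Wegner estimate; compare \cite{St}.

\begin{Lemma}\label{weg}
Let $|I|\le 2M+1$, $0<a\le1$ and $\theta\in\R$. For every $B$ and $x$,
$$
\mathbb P\big\{\dist(\theta,\cZ(BR_{a\Theta_M},x,I))\le t\big\}\le CM^4t/a .
$$
\end{Lemma}

\begin{proof}
The event depends on $m\le CM$ variables. Adding $s$ to all of them translates $\cZ$ by $-as$. So on each line parallel to the diagonal of $[0,1]^m$, the event has $s$-measure at most $CM^3t/a$. Integrate over the $m$ faces through which these lines enter the cube.
\end{proof}

\section{Quantitative estimates along nonresonant orbits}\label{s3}

In this section $A$ is a reference cocycle with $\lambda=L(A)>0$. The constants, and the meaning of ``large'', may depend on $A$ and on the fixed exponents.

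\subsection{Growth}

\begin{Lemma}\label{growth}
\begin{enumerate}
\item Let $p,T>0$ and $\ell=\lceil T\ln M\rceil$. Then $L_\ell(B)\to\lambda$ as $M\to\infty$, uniformly for $\|B-A\|_K\le M^{-1/p}$.
\item Given $p,\eta>0$, there are $T,\varepsilon>0$ such that the following holds for large $M$. Suppose $\|B-A\|_K\le\varepsilon$ and $L_\ell(B)\ge\lambda-\varepsilon$, where $\ell=\lceil T\ln M\rceil$. If $|I|=M$, and $I$ becomes $M^{-p}$-nonresonant at $x$ after removing at most $3\sqrt M$ sites from its ends, then
$$
\|B_I(x)\|\ge e^{(\lambda-\eta)M}.
$$
\end{enumerate}
In particular, the conclusion of (2) holds for large $M$ if $\|B-A\|_K\le M^{-1/p}$.
\end{Lemma}

\begin{proof}
(1) Use \eqref{upper} with $\gamma=1/(4pT)$. Telescoping gives $\|B_\ell-A_\ell\|_0\le C\ell e^{(\lambda-3\gamma)\ell}$. By Kingman's theorem for $A$, the bounded functions $\ell^{-1}\ln\|B_\ell\|$ tend to $\lambda$ in measure, uniformly in $B$.

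(2) We may assume $\eta<\lambda$. Put $T=4(p+1)/\eta$, $\gamma=\min(\eta/8,1/(8T\nu))$ and $f=\ell^{-1}\ln\|B_\ell\|\ge0$. Given $\varepsilon_1>0$, for small $\varepsilon$ and large $M$ we have $f\le\lambda+\varepsilon_1$ and $\int f\ge\lambda-\varepsilon_1$. So $G=\{f\ge\lambda-\gamma\}$ has measure at least $1-2\varepsilon_1/\gamma$. By \eqref{upper}, $f\ge\lambda-2\gamma$ on the $e^{-3\gamma\ell}$-neighborhood of $G$.

Since $e^{3\gamma\ell\nu}\le\sqrt M$, \eqref{equi} shows that the average of $f$ over the shortened interval is at least $\lambda-\eta/3$, if $\varepsilon_1$ is small. Choosing a suitable residue class modulo $\ell$, we cut this interval, up to $O(\ell)$ sites at its ends, into blocks $I_l$ of length $\ell$ with
$$
\sum_l\ln\|B_{I_l}(x)\|\ge(\lambda-\eta/2)M .
$$
Lemma \ref{res}(3) loses at most $(M/\ell)(p+1)\ln M\le\eta M/4$. Restoring the ends loses $O(\sqrt M)$.
\end{proof}

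\begin{Lemma}\label{mean}
Let $p,\varepsilon>0$, let $N$ be large and put $N_i=N^{2^i}$. Suppose that $\|B-A\|_K\le N^{-1/p}$ and that
\begin{equation}\label{meas}
\mes\{x:[0,N_i)\text{ is $N_i^{-p}$-resonant at }x\}\le N_i^{-1/4}
\end{equation}
for $1\le i\le i_1$. Then $L_{N_i}(B)\ge\lambda-\varepsilon$ for these $i$.
\end{Lemma}

\begin{proof}
Integrating Lemma \ref{res}(3) gives, for $\ell\le N_i$,
$$
L_{N_i}(B)\ge L_\ell(B)-C\Big(\frac{\ln N_i}{\ell}+\frac\ell{N_i}+N_i^{-1/4}\Big).
$$
For $i=1$ take $\ell=\lceil T\ln N\rceil$ with $T$ large, and use Lemma \ref{growth}(1). For $i>1$ take $\ell=N_{i-1}$. The sum of the errors for $i>1$ tends to $0$ as $N\to\infty$.
\end{proof}

\subsection{Jets of the stable and unstable directions}

\begin{Lemma}\label{jets}
Let $0<\eta\le\lambda/(100K)$. Let $B$ be close to $A$ in $C^K$, let $n$ be large, and suppose $\|B_n(x)\|\ge e^{(\lambda-2\eta)n}$.
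\begin{enumerate}
\item Put $P(h)=B_n(x+e^{-3\eta n}h)$. The $K$-jets at $h=0$ of $s(P(h))$, $u(P(h))$ and $(\|P(h)\|/\|P(0)\|)^{\pm1}$ are bounded by a constant.
\item $|j^K(s_{n+1}-s_n)(x)|\le e^{-3\lambda n/2}$.
\end{enumerate}
The same holds for $B_{-n}$ and $u_n$.
\end{Lemma}

\begin{proof}
By \eqref{upper}, $P(h)/\|P(0)\|$ has a bounded $K$-jet. The norm and the singular directions are smooth functions near the compact set of matrices with norm $1$ and $|\det|\le1/2$. This gives (1).

For (2), apply \eqref{det} to $B_{n+1}$ and $v=e(s_n)$. Here
$$
B_{n+1}v=\pm\|B_n\|^{-1}B(\cdot+n\alpha)\,e(u(B_n)+\pi/2).
$$
By (1), which holds for $B_{n+1}$ with another constant, the jet of $\sin(s_{n+1}-s_n)$ is at most $Ce^{3K\eta n}e^{-2(\lambda-2\eta)n}$.
\end{proof}

\begin{Definition}
A point $x$ is \emph{$(p,M)$-regular} for $B$ if both $[\lceil\sqrt M\rceil,M)$ and $[-M,-\lceil\sqrt M\rceil)$ are $M^{-p}$-nonresonant at $x$. A finite set $X\subset\T^d$ is \emph{$(p,M)$-separated} if the points $x+n\alpha$, for distinct pairs $(x,n)$ with $x\in X$ and $|n|\le M$, are at mutual distance at least $M^{-p}$.
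\end{Definition}

Suppose that $x$ is $(p,M)$-regular for $A$ for all large $M$. By Lemmas \ref{growth} and \ref{jets}, the jets of $s_M$ and $u_M$ at $x$ converge, with error $O(e^{-3\lambda M/2})$. We put
$$
\Phi_x=\lim_{M\to\infty}j^K\varphi_M(x).
$$

\begin{Definition}
A \emph{tangency system} $(A,X)$ consists of a cocycle with $L(A)>0$ and a nonempty finite set $X$ with two properties. First, for some $p\in\N$, called its exponent, and all large $M$, the set $X$ is $(p,M)$-separated and its points are $(p,M)$-regular. Second, $\Phi_x(0)=0$ for all $x\in X$.
\end{Definition}

\begin{Lemma}\label{local}
Let $(A,X)$ be a tangency system of exponent $p$, and let $x\in X$. There are $M_0$ and $C$ such that the following holds for large $N$ and every $\psi$ with $\|\psi\|_K\le1$. On the set $|y-x|,|\theta|\le N^{-2p-1}$, the point $y$ is $(p+1,M)$-regular for $AR_{\theta\psi}$ whenever $M_0\le M\le N^2$. On this set the directions $s_N$ and $u_N$ of $AR_{\theta\psi}$ have $C^K$ norm at most $C$ as functions of $(y,\theta)$.
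\end{Lemma}

\begin{proof}
Regularity follows from Lemma \ref{res}(2). Lemma \ref{growth} then gives the hypothesis of Lemma \ref{jets} for $M_0\le n\le N$. The estimate \eqref{upper} and the proof of Lemma \ref{jets} are unchanged if $\theta$ is treated as one more variable. Sum the increments from $M_0$ to $N$.
\end{proof}

\subsection{From finite scale to infinite scale}

\begin{Proposition}\label{complete}
Let $p,m\in\N$ and $q=4pK+20$, and let $N$ be large. Suppose that $\|B-A\|_K\le N^{-1/p}$ and $\#X\le m$. Suppose that $X$ is $(p,M)$-separated for all $M\ge N$, and that its points are $(p,M)$-regular for $B$ when $N\le M\le N^2$. Let $P_x$, $x\in X$, be polynomials of degree at most $K$ with
$$
P_x(0)=0,\qquad |P_x-j^K\varphi_N(x)|\le N^{-q}.
$$
Then there is a tangency system $(B',X)$ with $\|B'-B\|_K\le1/N$ and $\Phi_x=P_x$.
\end{Proposition}

\begin{proof}
Put $N_i=N^{2^i}$. Corrections of radius $N_2^{-p}/2$ make $j^K\varphi_{N_0}(x)=P_x$. We now perform steps $i=0,1,\dots$. At the start of step $i$ we have $j^K\varphi_{N_i}(x)=P_x$, and $B$ denotes the current cocycle.

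\emph{Shift.} Let $\chi$ vanish near the sites $x+n\alpha$ with $x\in X$ and $-N_i\le n<N_i$. Let it equal $1$ outside the balls of radius $N_{i+2}^{-p}/2$ around them, with $\|\chi\|_K\le CN_i^{4pK}$. Replace $B$ by $BR_{\theta\chi}$, where $\theta\in[0,N_i^{14-2q}]$ is chosen so that:
\begin{itemize}
\item[(a)] $[N_i,N_{i+2})$ and $[-N_{i+2},-N_i)$ are $N_{i+1}^{-q}$-nonresonant at every $x\in X$;
\item[(b)] $[0,N_{i+1})$ is $N_{i+1}^{-q}$-nonresonant outside a set of measure $O(1/N_i)$.
\end{itemize}
Such a $\theta$ exists. Indeed, $\chi=1$ at the sites in (a), so by Lemma \ref{res}(1), (a) excludes a proportion $O(N_i^{-2})$ of the parameters. The points whose orbit of length $N_{i+1}$ meets $\{\chi\ne1\}$ have measure $O(1/N_i)$. For each other point the excluded proportion is again $O(N_i^{-2})$, and Fubini's theorem gives (b). The shift does not change $j^K\varphi_{N_i}(x)$.

\emph{Correction.} Make $j^K\varphi_{N_{i+1}}(x)=P_x$ by corrections of radius $N_{i+2}^{-p}/2$.

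We claim, by induction, that the polynomials added in step $i$ are $O(e^{-\lambda N_i})$. As long as this holds, the total change is at most $1/N$ in $C^K$. Moreover, the changes made after the shift of step $i$ add up to $o(N_{i+1}^{-q})$ in $C^0$. By Lemma \ref{res}(2), (a) and (b) then persist with $q+1$ in place of $q$, and so does the initial regularity.

Consider the cocycle just after the shift of step $i$. The points of $X$ are $(q+1,M)$-regular for $N_i\le M\le N_{i+1}$, by (a) of the previous step or by assumption. Take $T,\varepsilon$ from Lemma \ref{growth}(2) for the exponent $q+1$ and $\eta=\lambda/(100K)$, with $\varepsilon<\lambda$. By (b) and Lemma \ref{mean}, $L_{N_{i+1}}\ge\lambda-\varepsilon/2$. Subadditivity gives $L_\ell\ge\lambda-\varepsilon$ for $\ell=\lceil T\ln M\rceil$. Lemmas \ref{growth} and \ref{jets} now give $j^K(\varphi_{N_{i+1}}-\varphi_{N_i})(x)=O(e^{-\lambda N_i})$, which proves the claim.

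The cocycles converge in $C^K$ to some $B'$. The points of $X$ are $(q+1,M)$-regular for $B'$ for all $M\ge N$, and $L(B')>0$ by Lemma \ref{mean}. From step $i$ on, $j^K\varphi_{N_i}(x)$ is affected only by the corrections at $x$, whose sum is $O(e^{-\lambda N_i})$. Hence $\Phi_x=P_x$.
\end{proof}

\section{Tangencies of high order}\label{s4}

\begin{Theorem}\label{flat}
Let $d\ge2$, and let $A$ be non-uniformly hyperbolic and homotopic to a constant. There are tangency systems $(B,\{x_0\})$ with $\Phi_{x_0}=0$ and $B$ arbitrarily close to $A$ in $C^K$.
\end{Theorem}

\subsection{Existence of tangencies}
Write $\xi_x$ for the linear part of $\Phi_x$, and $\partial$ for a partial derivative in $x$.

\begin{Lemma}\label{grad}
Suppose that $\lambda=L(B)>0$, that $x$ is $(p,M)$-regular for all large $M$, and that $v_n=B_n(x)v_0$, $n\in\Z$, is polynomially bounded, where $v_0$ is a real unit vector. Then $v_n$ decays exponentially, $v_0$ is unique up to sign, $\Phi_x(0)=0$, and
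$$
\lim_{n\to\infty}\partial\varphi_n(x)=\sum_{n\in\Z}\det(v_n,Y_nv_n),\qquad Y_n=(B^{-1}\partial B)(x+n\alpha).
$$
\end{Lemma}

\begin{proof}
We have $\sigma=\|B_n(x)\|=e^{(\lambda+o(1))n}$. By \eqref{det}, the direction of $v_0$ is $\lim s_n(x)$, and likewise it is $\lim u_n(x)$. With the right sign, $w=e(s_n(x))$ is $O(e^{-3\lambda n/2})$-close to $v_0$. So $|B_j(x)w-v_j|\le Ce^{-\lambda n/3}$ for $0\le j\le n$. Since $|B_n(x)w|=\sigma^{-1}$, the sequence $v_n$ decays exponentially.

Let $y_{ab}$ be the entries of $B_n^{-1}\partial B_n=\sum_{j=0}^{n-1}B_j^{-1}Y_jB_j$ in the positive orthonormal basis whose second vector is $w$. Differentiating the eigenvectors of $B_n^*B_n$ gives
$$
\partial s_n(x)=\frac{y_{12}+\sigma^{-4}y_{21}}{1-\sigma^{-4}},\qquad y_{12}=-\sum_{j=0}^{n-1}\det(B_jw,Y_jB_jw).
$$
Since $|y_{21}|\le e^{(2\lambda+o(1))n}$, we get $\partial s_n(x)\to-\sum_{j\ge0}\det(v_j,Y_jv_j)$. The same computation for $B_{-n}$ gives $\partial u_n(x)\to\sum_{j<0}\det(v_j,Y_jv_j)$.
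\end{proof}

\begin{Proposition}\label{exist}
Let $A$ be as in Theorem \ref{flat}. Arbitrarily close to $A$ in $C^K$ there is a tangency system with $\sum_{x\in X}c_x\xi_x=0$ for some $c_x>0$.
\end{Proposition}

\begin{proof}
\textbf{Step 1: a random perturbation.} Let $N$ be a large power of $2$. Put $B=AR_\Theta$, where $\Theta=\sum_MM^{-\nu K-2}\Theta_M$, the sum runs over the powers of two $M\ge N$, and the fields are independent. Then $\|B-A\|_K\le CN^{-2}$. Let $p=\nu K+16$.

Let $I,I'\subset[-M,M]$ be intervals such that the sites $x+I\alpha$ are at distance at least $M^{-\nu}$ from the sites $y+I'\alpha$. Condition on everything except the variables of $\Theta_M$ involved in $y+I'\alpha$. Lemmas \ref{res}(1) and \ref{weg} give
\begin{equation}\label{two}
\mathbb P\{\dist(\cZ(B,x,I),\cZ(B,y,I'))\le2M^{-p}\}\le CM^{-7}.
\end{equation}
We can therefore fix a realization with the following two properties.
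\begin{itemize}
\item[(i)] For $x$ in an invariant set $G$ of full measure and all large dyadic $M$, any two disjoint intervals in $[-M,M]$ have sets $\cZ$ at distance more than $2M^{-p}$.
\item[(ii)] $L(B^\theta)>0$ for $|\theta|<1/N$.
\end{itemize}
Property (i) holds almost surely, by \eqref{two} with $y=x$, the Borel--Cantelli lemma and Fubini's theorem. For (ii), take $I=I'=[0,M)$. The pairs $(x,y)$ to which \eqref{two} does not apply have measure $O(M^{-7})$. So with probability close to $1$, for every dyadic $M\ge N$, the pairs satisfying the inequality in \eqref{two} have measure at most $M^{-2}$. Then, for every $\theta$, the set of points at which $[0,M)$ is $M^{-p}$-resonant for $B^\theta$ has measure at most $1/M$. Lemma \ref{mean} gives (ii).

\textbf{Step 2: polynomially bounded solutions.} Let $x\in G$ and $|\theta|<1/N$, and suppose that $v_n=B^\theta_n(x)v_0$ is polynomially bounded, with $v_0$ a real unit vector. For $P,P'\in SL(2,\R)$, expansion in the basis $v_0,v_0^\perp$ gives
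$$
\|PP'\|\le|Pv_0|\,\|P'\|+\|P\|\,|P'^{-1}v_0| .
$$
Hence $\|B^\theta_{[-W,W)}(x)\|\le e^{(L(B^\theta)+o(1))W}$. By Lemma \ref{growth} with reference cocycle $B^\theta$,
\begin{equation}\label{center}
[-W,W)\text{ is $W^{-p'}$-resonant at $x$, for every $p'$ and all large }W .
\end{equation}
Take $W=\lceil\sqrt M\rceil$ and use (i). It follows that $x$ is $(p+1,M)$-regular for $B^\theta$ for all large $M$, so Lemma \ref{grad} applies.

Let $x'$ be another such point for the same $\theta$. Suppose that $|x+n\alpha-x'|\le|n|^{-p-2}$ with $|n|$ large, and let $W=\lfloor|n|/2\rfloor$. By \eqref{center} for $x'$ and Lemma \ref{res}(2), the interval $n+[-W,W)$ is $C|n|^{-p-2}$-resonant at $x$. This contradicts the $(p+1,2|n|)$-regularity of $x$. Therefore any finite set of such points on distinct orbits forms a tangency system for $B^\theta$.

\textbf{Step 3: a unitary operator.} We use the correspondence between cocycles and quantum walks, or CMV matrices; see \cite{CGMV,DFLY}. Identify $\R^2$ with $\C$, so that $B(x)f=af+b\bar f$ with $|a|^2-|b|^2=1$. The complexification of $B$ is $\big(\begin{smallmatrix}a&b\\\bar b&\bar a\end{smallmatrix}\big)$. The matrix
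$$
\mathcal C(x)=\frac1{\bar a}\begin{pmatrix}1&b\\-\bar b&1\end{pmatrix}
$$
is unitary, its determinant is $a/\bar a$, and
\begin{equation}\label{scatter}
B(f,g)=(f',g')\iff\mathcal C(f,g')=(f',g).
\end{equation}
On $\ell^2(\Z,\C^2)$ let $U_x=\mathcal S\bigoplus_n\mathcal C(x+n\alpha)$, where $(\mathcal S\psi)_n=(\psi^1_{n-1},\psi^2_{n+1})$. By \eqref{scatter}, a sequence $(f_n,g_n)$ is a complex solution for $B^\theta$ if and only if $\psi_n=(e^{i\theta}f_n,g_{n+1})$ solves $U_x\psi=e^{-i\theta}\psi$.

Let $\Gamma=\{e^{-i\theta}:|\theta|<1/N\}$. By Sch'nol's theorem, the spectral measures of $U_x$ are carried by the points with a nonzero polynomially bounded solution. Apply Step 2 to the real and imaginary parts of such a solution. We find that for $x\in G$ the spectrum of $U_x$ in $\Gamma$ is pure point and simple, and that the eigenvectors come from real solutions. Denote the normalized eigenvectors by $\psi^{x,z}$.

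Since $A$ is not uniformly hyperbolic, it has a nonzero bounded solution at some $x$ \cite{DF}. So $1$ is in the spectrum of the corresponding operator for $A$. As $\|B-A\|_0\le CN^{-2}$, the spectrum of $U_x$ meets $\Gamma$ for an open set of $x$. By covariance under the shift, the measure
$$
d\mu(x,z)=\sum_{z'\in\Gamma}|\psi_0^{x,z'}|^2\,d\delta_{z'}(z)\,dx
$$
is nonzero. Here the sum is over the eigenvalues.

\textbf{Step 4: a trace identity.} Let $Q=-i\,\mathcal C^{-1}\partial\mathcal C$. Differentiate \eqref{scatter} with $(f,g')$ fixed, and use that $B$ preserves the form $[w,w']=\bar w_1w_1'-\bar w_2w_2'$. With $w=(f,g)$ we get
$$
i\langle(f,g'),Q(f,g')\rangle=\overline{f'}\partial f'+\bar g\,\partial g=[w,B^{-1}(\partial B)w].
$$
If $w=(f,\bar f)$ represents a real vector $v$, the right side is $2i\det(v,B^{-1}(\partial B)v)$. Let $\partial$ run over the $d$ partial derivatives, and define the bounded vector
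$$
\zeta(x,z)=\sum_n\langle\psi^{x,z}_n,Q(x+n\alpha)\psi_n^{x,z}\rangle .
$$
By Lemma \ref{grad}, $\zeta(x,e^{-i\theta})$ is a positive multiple of $\xi_x$ for the cocycle $B^\theta$. It is constant along the orbit of $x$.

On covariant families of bounded operators, $\mathcal T(F)=\int\tr F_x(0,0)\,dx$ is a trace. For $n\ne0$ we have
$$
0=\mathcal T(\partial U^n)=in\,\mathcal T(U^nQ).
$$
Also $\mathcal T(Q)=2\int\partial\arg a\,dx=0$, because $B$ is homotopic to a constant. So $\mathcal T(\chi(U)Q)=0$ for every bounded Borel function $\chi$. Take $\chi$ supported in $\Gamma$, insert $1=\sum_n|\psi^{x,z}_n|^2$, and translate $x$ by $n\alpha$ in the $n$-th term. This gives
$$
0=\int\sum_z\chi(z)\langle\psi_0^{x,z},Q(x)\psi_0^{x,z}\rangle\,dx=\int\chi(z)\zeta(x,z)\,d\mu .
$$
Disintegrate $\mu$ with respect to $z$. For some $z=e^{-i\theta}$ we get a probability measure, carried by points as in Step 2, for which $\zeta(\cdot,z)$ has mean zero. In $\R^d$, the mean of a function lies in the convex hull of its values. This gives the required finite set $X$ for $B^\theta$, with its points on distinct orbits.
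\end{proof}

\subsection{Merging two tangencies}

\begin{Lemma}\label{merge}
Let $(A,X)$ be a tangency system, let $x\ne x'$ belong to $X$, and let $1\le j\le K$. Let $c\ne0$, with $c>0$ if $j$ is odd. There are tangency systems $(B,X\setminus\{x'\})$, with $B$ arbitrarily close to $A$ in $C^K$, whose jet at $x$ is
$$
\Phi_x(h)+c\,\xi_{x'}(h)^j+O(|h|^{j+1}),
$$
and whose jets at the other points are unchanged.
\end{Lemma}

\begin{proof}
Let $p$ be the exponent of the system. Put $\lambda=L(A)$, $\eta=\lambda/(100K)$, $\xi=\xi_{x'}$ and $a=2pK+1$. For large $N$ choose $n\in[N^{a\nu},2N^{a\nu}]$ such that $y=x+n\alpha$ satisfies $|y-x'|\le N^{-a}$. Put
$$
N'=n^3,\qquad H=N'^2,\qquad X'=X\setminus\{x'\}.
$$
All these scales are bounded by fixed powers of $N$.

\textbf{Step 1.} By Lemma \ref{local}, $j^K\varphi_N(y)$ is bounded and $j^1\varphi_N(y)=\xi+O(N^{-a})$. A correction of radius $N^{-2p}/4$ at $y$ makes $j^1\varphi_N(y)=\xi$. Its $C^K$ norm is $O(1/N)$. It touches no other site $z+l\alpha$ with $z\in X'\cup\{y\}$ and $|l|\le N^2$.

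\textbf{Step 2.} The sites $z+l\alpha$ with $z\in X'$ and $-H\le l<H$ are at mutual distance at least $H^{-p}$. Remove from them the sites $z+l\alpha$ with $z\in X'\cup\{y\}$ and $-N\le l<N$. What is left is a bounded number of intervals. Perform a shift as in Proposition \ref{complete}, vanishing near the removed sites, with $|\theta|\le H^{-pK-1}$. By Lemma \ref{res}(1) we can make the remaining intervals $H^{-pK-5}$-nonresonant.

The cocycle is now $O(1/N)$-close to $A$ in $C^K$. The points of $X'\cup\{y\}$ are still $(p+1,M)$-regular for $N\le M\le N^2$, by Lemma \ref{res}(2). For $M>N^2$ we have the nonresonance just obtained. So Lemma \ref{growth}, with a large fixed exponent, gives
$$
\|B_{\pm M}(z)\|\ge e^{(\lambda-\eta)M},\qquad z\in X'\cup\{y\},\quad N\le M\le N',
$$
with the restriction $M\le n$ forward from $x$ and backward from $y$. In these ranges the jets of $s_M$ and $u_M$ differ from those of $s_N$ and $u_N$ by $O(e^{-\lambda N})$. Define
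$$
f(h)=u_{N'}(x+h)-s_n(x+h),\qquad g(h)=u_n(y+h)-s_{N'-n}(y+h).
$$
At $h=0$ we have $j^Kf=\Phi_x+O(e^{-\lambda N})$ and $j^1g=\xi+O(e^{-\lambda N})$, and $j^Kg$ is bounded.

\textbf{Step 3.} Let $\sigma(h)=\|B_n(x+h)\|$. The assumption on $c$ allows us to choose a real $t$ with
$$
c\,t^{j+1}=\sigma(0)^{-2}.
$$
Then $|t|\le e^{-\lambda n/K}$. A correction of radius $H^{-p}/2$ and size $O(e^{-\lambda N})$ at $y$ makes $j^1g=\xi-t$. It changes neither $f$ nor $\sigma$ near $0$.

Write $B_{N'}(x+h)=P'P$, with $P=B_n(x+h)$ and $P'=B_{N'-n}(y+h)$. Apply \eqref{det} to $P'P$ and $v=P^{-1}e(s(P'))$. Lemma \ref{jets}(1) applies to $P'$ and to $P'P$, and the jets of $P^{\pm1}$ are at most $e^{Cn}$. So the $K$-jets of $s(P'P)$ and $P^{-1}\cdot s(P')$ differ by $O(e^{-\lambda N'})$. By \eqref{pull},
\begin{equation}\label{cf}
\varphi_{N'}(x+h)=f(h)-\arctan\big(\sigma(h)^{-2}\cot g(h)\big)+O(e^{-\lambda N'})
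\end{equation}
in the sense of $K$-jets at $0$.

Now replace $h$ by $th$, and put $\epsilon=e^{-\lambda n/(2K)}\ge|t|e^{3\eta n}$. In the sense of $K$-jets,
$$
\sigma(th)^{-2}=ct^{j+1}(1+O(\epsilon)),\qquad t\cot g(th)=\frac1{\xi(h)-1}+O(t).
$$
Hence
$$
-\arctan\big(\sigma(th)^{-2}\cot g(th)\big)=ct^j\Big(\frac1{1-\xi(h)}+O(\epsilon)\Big).
$$
In the original variable, the term of degree $l$ is $ct^{j-l}(\xi^l+O(\epsilon))$. So \eqref{cf} shows that the $j$-jet of $\varphi_{N'}$ at $x$ is that of $\Phi_x+c\xi^j$, up to $O(e^{-\lambda N})$. At the other points $z\in X'$ we have $j^K\varphi_{N'}(z)=\Phi_z+O(e^{-\lambda N})$.

These errors are smaller than any fixed negative power of $N'$. Since $\sqrt{N'}\ge n+N$, Step 2 gives regularity of $X'$ at all scales in $[N',N'^2]$, with a fixed exponent. Apply Proposition \ref{complete} at scale $N'$, leaving the terms of degree greater than $j$ at $x$ as they are.
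\end{proof}

\subsection{Splitting a tangency}
This is the step that needs $d\ge2$.

\begin{Lemma}\label{split}
Let $(A,\{x\})$ be a tangency system with $\Phi_x=F+O(|h|^3)$, where $F$ is a nondegenerate quadratic form. Let $\epsilon=\pm1$, and let $h_1,\dots,h_m$ be distinct points of the quadric $\{F=\epsilon\}$. There are tangency systems $(B,\{x_1,\dots,x_m\})$ with $B$ arbitrarily close to $A$ in $C^K$, and with a positive multiple of $\xi_{x_l}$ arbitrarily close to $dF(h_l)$ for each $l$.
\end{Lemma}

\begin{proof}
Let $p$ be the exponent of the system and $t=N^{-2pK}$. By Lemma \ref{local}, $t^{-2}\varphi_N(x+th)\to F(h)$ in $C^1$ on compact sets as $N\to\infty$. Fix small disjoint neighborhoods $O_l$ of the $h_l$ in the quadric. For large $N$ and each $h\in O_l$, there is $s$ close to $1$ with $\varphi_N(x+tsh)=\epsilon t^2$. We choose points $x_l=x+tsh$ of this form successively, so that
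$$
|x_l-x_{l'}-n\alpha|\ge(t^{-1}+|n|)^{-3},\qquad l'<l,\quad n\in\Z .
$$
This is possible. A ball of radius $\delta<t$ excludes a subset of $O_l$ of diameter $O(\delta/t)$. As $d-1\ge1$, this subset has surface measure $O(\delta/t)$. The total excluded measure is $O(t)$.

The set $\{x_l\}$ is then $(p',M)$-separated for a fixed $p'$ and all $M\ge N$. Subtract the constant $\epsilon t^2$ from $\varphi_N$ by a correction of radius $N^{-2p}/4$ at $x$, whose bump function equals $1$ near all the $x_l$. Now $\varphi_N(x_l)=0$. By Lemma \ref{res}(2), the $x_l$ are $(p+1,M)$-regular for $N\le M\le N^2$. Apply Proposition \ref{complete} with $P_{x_l}=j^K\varphi_N(x_l)$.
\end{proof}

\subsection{Proof of Theorem \ref{flat}}
We make finitely many perturbations, each arbitrarily small in $C^K$. Start from Proposition \ref{exist}. Repeated use of Lemma \ref{merge} with $j=1$ gives a system consisting of one point $x$, with $\xi_x=0$. Proposition \ref{complete}, applied to this system at a large scale, allows small changes of $\Phi_x$. So we may assume that $\xi_x=0$ and that the quadratic part $F$ is nondegenerate. Choose $\epsilon$ such that $\{F=\epsilon\}$ is nonempty.

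The positive multiples of the forms $dF(h)$, $F(h)=\epsilon$, make up a nonempty open symmetric cone. The $j$-th powers of the linear forms in any nonempty open set span the space $\mathcal P_j$ of homogeneous polynomials of degree $j$. Since $d\ge2$, we can therefore choose disjoint finite symmetric subsets $H_1,\dots,H_K$ of the quadric, such that the powers $dF(h)^j$, $h\in H_j$, span $\mathcal P_j$. For odd $j$ they span it with nonnegative coefficients, by symmetry. Both spanning properties survive small changes of the forms.

Apply Lemma \ref{split} to these points and one more. We obtain a system $\{x_0\}\cup X_1\cup\dots\cup X_K$, in which the forms $\xi_x$, $x\in X_j$, have the same spanning properties. For $j=1,\dots,K$ in turn, write the term of degree $j$ of the current jet $\Phi_{x_0}$ as $-\sum_{x\in X_j}c_x\xi_x^j$, with $c_x\ge0$ if $j$ is odd. Merge the points with $c_x\ne0$ into $x_0$ by Lemma \ref{merge}. This removes the term of degree $j$ and does not affect the lower ones. At the end $\Phi_{x_0}=0$, and we discard the unused points.\qed

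\section{From a flat tangency to an invariant conformal structure}\label{s5}

Let $SL(2,\R)$ act on the upper half-plane $\HH$ by M\"obius maps. In this section $\mathrm i=\sqrt{-1}$, and $i$ is an index.

\begin{Theorem}\label{conf}
Let $(A,\{x_0\})$ be a tangency system with $\Phi_{x_0}=0$. Arbitrarily close to $A$ in $C^r$ there is a cocycle $B'$ for which some $Z\in C^r(\T^d,\HH)$ satisfies $B'(x)\cdot Z(x)=Z(x+\alpha)$.
\end{Theorem}

Let $\lambda=L(A)$, and let $p$ be the exponent of the system. Put $T=4(2j+1)$, where the integer $j$ will be chosen in Section \ref{est}. It depends only on $A$, $r$ and $d$. We then let $N\to\infty$, and we put
$$
\rho=N^{-2p-2},\qquad\Omega=x_0+[-\rho,\rho]^d,\qquad M=\rho^{-3\nu^2},\qquad\rho_1=\rho^{8\nu^3}.
$$

\subsection{Control sites}
By Dirichlet's theorem and the Diophantine condition, there are an integer $k$ and a number $\delta$ with
$$
0<|k|\le\rho^{-2\nu},\qquad k\alpha_1\equiv\delta\pmod 1,\qquad\rho^{2\nu^2}\le\delta\le\rho^{2\nu}.
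$$
Put $J=1/(3T\delta)$. For $x\in\R^d$ and $i,n\in\Z$ define
$$
t(x,n)=3T(kx_1+n\delta),\qquad n_i(x)=\min\{n:t(x,n)\ge i,\ x+n\alpha\in\Omega\}.
$$
Every orbit segment of length $\rho^{-\nu}=o(J)$ meets $\Omega$. Hence
$$
n_{i+1}-n_i=(1+o(1))J .
$$
The $n_i$ are the \emph{control sites}. The indices $3c,3c+1,3c+2$ form the \emph{cell} $c$, and the cells $Tm,\dots,Tm+T-1$ form the \emph{period} $m$.

Translating $x$ by $\alpha$ or by an integer vector only relabels the sites and shifts the indices by a whole number of periods. All the objects below will be \emph{covariant} under these relabelings. Cutoff functions are obtained by mollifying indicator functions with a fixed kernel, so they are covariant too.

Let $F_i$ be the set of discontinuity points of $n_i$. For a cocycle $B$ and a number $\rho_2>0$, let $X_i$ be the union of the two sets
$$
\{x:\dist(x,F_i)\le3\rho_1\},\qquad\{x:[n_i(x),n_{i+1}(x))\text{ is $\rho_2$-resonant at }x\}.
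$$

\begin{Lemma}\label{sparse}
There is $p'$, independent of $N$, such that the following holds for large $N$ and $\rho_2=\rho^{p'}$. There is $B=AR_\psi$ with $\|\psi\|_K\le\rho^K$ such that, for every $x$, at most $6d+1$ indices $i$ with $|n_i(x)|\le M/2$ satisfy $\dist(x,X_i)\le7\rho_2$.
\end{Lemma}

\begin{proof}
We take $p'>8\nu^3$. Suppose first that $\dist(x,F_i)\le4\rho_1$. Then one of two things happens. Either $|t(x,n)-i|\le12T|k|\rho_1$ for some $n$. Or, for some $n$ with $|t(x,n)-i|<1/2$, a coordinate of $x+n\alpha$ is within $4\rho_1$ of its value on one of the $2d$ faces of $\Omega$. We have \eqref{sep}, and also $\|3Tkn\alpha_1\|_{\R/\Z}\ge\rho^{5\nu^3}$ for $0<|n|\le2M$. So the first event, and the event for each face, occurs for at most one $n\in[-M,M]$. This accounts for at most $2d+1$ indices.

For the resonances take $\psi=a\Theta_M$ with $a=\rho^{K+1}M^{-\nu K}$. We may assume $x\in[0,1]^d$. Let $x'$ be the nearest point of a fixed $\rho_2$-net. If $x$ is within $7\rho_2$ of the second set in $X_i$, then by Lemma \ref{res}(2) the interval $\{n:i-1\le t(x',n)\le i+2\}$ is $C\rho_2$-resonant at $x'$. Among more than $4d$ such indices, $d+1$ are congruent modulo $4$. Their intervals are disjoint, so the corresponding events are independent. By Lemma \ref{weg}, the probability that this happens for some $x'$ and some indices is at most
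$$
C\rho_2^{-d}M^{d+1}(M^4\rho_2/a)^{d+1}.
$$
This is less than $1$ if $p'$ is large.
\end{proof}

Fix this $B$. From now on $\varphi_N$ refers to $B$. Since $\Phi_{x_0}=0$, Lemma \ref{local} and Taylor's formula give
\begin{equation}\label{small}
\|\varphi_N\|_{C^r(\Omega)}\le C\rho^{K-r}=C\rho\,\rho_1^{\,r}.
\end{equation}

Let $Y_c=X_{3c-1}\cup\dots\cup X_{3c+3}$, and let $Y^m$ be the union of the $Y_c$ over the cells of period $m$. Choose smooth functions with values in $[0,1]$ as follows:
$$
\begin{array}{c|c|c}
&\text{equal to $0$ where}&\text{equal to $1$ where}\\\hline
\beta_i&\dist(x,F_i)\le\rho_1&\dist(x,F_i)\ge3\rho_1\\
\gamma_c&\dist(x,Y_c)\le\rho_2&\dist(x,Y_c)\ge2\rho_2\\
\chi'_m&\dist(x,Y^m)\le3\rho_2&\dist(x,Y^m)\ge4\rho_2\\
\chi_m&\dist(x,Y^m)\le5\rho_2&\dist(x,Y^m)\ge6\rho_2
\end{array}
$$
We have $\|\beta_i\|_r\le C\rho_1^{-r}$. Call a function \emph{tame} if its $r$-jets are uniformly $e^{o(J)}$. The functions $\gamma_c$, $\chi_m'$ and $\chi_m$ have derivatives bounded by powers of $J$, so they are tame.

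\subsection{Prescribing the matrix of a cell}
Put $P_i(x)=B_{[n_i,n_{i+1})}(x)$. Let $x$ lie outside the closure of $Y_c$. Then the sites $n_{3c-1},\dots,n_{3c+3}$ are locally constant, and the intervals between them are $\rho_2$-nonresonant.

The numbers $J$, $\rho^{-K}$ and $\rho_2^{-1}$ lie between fixed positive powers of $N$. So Lemma \ref{growth} applies, for any fixed $\eta>0$, to all subintervals of length at least $N$. Using \eqref{svd}, write
$$
P_i=\pm R_{\hat u_{i+1}}D(a_ie^{\lambda J})R_{\pi/2-\hat s_i}.
$$
By \eqref{upper} and Lemma \ref{jets}(1), $a_i$ and $a_i^{-1}$ are tame. By Lemmas \ref{jets}(2) and \ref{local}, $\hat u_i$ and $\hat s_i$ have bounded $r$-jets, and
\begin{equation}\label{near}
\hat u_i-\hat s_i=\varphi_N(x+n_i\alpha)+O(e^{-\lambda N})
\end{equation}
in the sense of $r$-jets. For $i$ in the cell, and functions $w_i$ to be chosen, set
$$
\Gamma_i=R_{\hat u_i}D(e^{\lambda J/2}),\qquad W_i^*=R_{\hat s_i-\pi/2}\,S(e^{-\lambda J}w_i)\,R_{-\hat u_i}.
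$$
The frame $\Gamma_{3c+3}$ is defined by the same formula. The frames are defined up to sign, which does not affect their action on $\HH$. In $W_i^*$ we take lifts for which $\hat u_i-\hat s_i$ is small. The basic identity is
\begin{equation}\label{amplify}
\Gamma_{i+1}^{-1}P_iW_i^*\Gamma_i=\pm D(a_i)S(w_i).
\end{equation}
Thus $w_i$ enters the perturbation with the factor $e^{-\lambda J}$, but it enters the resulting matrix at full size.

We have $S(w)D(a)=D(a^{-1})S(a^2w)$. So the product of \eqref{amplify} over the cell, with its indices written as $0,1,2$, is
$$
\pm D(a_0a_2/a_1)\,S\big((a_1/a_0)^2w_2\big)\,S(a_0^2w_1)\,S(w_0).
$$
By \eqref{three}, we can make this product equal to $\pm G_c$ for any \emph{target} $G_c(x)\in SL(2,\R)$ with nonzero lower right entry. The $w_i$ are then given by explicit formulas.

Let $E_+(t)=\big(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\big)$ and $E_-(t)=\big(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\big)$. Call a target \emph{admissible} if it is $E_\pm(t)$ with $t$ tame, or $D(b)$ where $b^{\pm1}$ have $r$-jets at most $e^{\lambda J/2+o(J)}$. For an admissible target, \eqref{three} shows that the $r$-jets of the $w_i$ are at most $e^{\lambda J/2+o(J)}$. By \eqref{near}, $R_{\varphi_N}W_i^*$ is then $O(e^{-\lambda N})$-close to the identity in $C^r$. Here and below $\varphi_N$ is evaluated at $x+n_i\alpha$.

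Given admissible targets, we multiply $B$ on the right, at the site $n_i$, by
\begin{equation}\label{W}
W_i=R_{-\beta_i\varphi_N}\exp\big(\gamma_c\log(R_{\varphi_N}W_i^*)\big).
\end{equation}
The second factor is understood to be the identity where $\gamma_c=0$. Then $W_i$ is the identity near $F_i$, and $W_i=W_i^*$ where $\gamma_c=1$. By \eqref{small}, and because $\rho_2^{-1}$ is a power of $N$,
\begin{equation}\label{Wsmall}
|j^r(W_i-\mathrm{Id})(x)|\le C\rho .
\end{equation}

\subsection{The feedback rule}
Fix $x$. We define simultaneously the targets and a trajectory $(Z_n)_{n\in\Z}$ in $\HH$ of the perturbed matrices.

Consider the period $m$, whose first index is $i=3Tm$. If $x\notin\supp\chi'_m$, all its targets are the identity. Otherwise $\gamma_c=1$ near $x$ for all its cells, and we put
$$
z=\Gamma_i^{-1}\cdot Z_{n_i},\qquad z'=(1-\chi_m)z+\chi_m\,\mathrm i .
$$
Let $g=\big(\begin{smallmatrix}b&b'\\0&1/b\end{smallmatrix}\big)$, $b>0$, be the unique matrix of this form with $g\cdot z=z'$. It is the identity where $\chi_m=0$. We have
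\begin{equation}\label{word}
g=E_-(-\chi_m'/b)\,E_+(b-1)\,E_-(\chi'_m)\,E_+\big((b'-b+1)/b\big).
\end{equation}
Indeed, this is a matrix identity when $\chi_m'=1$, and it is trivial when $g=\mathrm{Id}$. With $\Lambda=e^{\chi'_m\lambda J/2}$, expand each of the four factors as
\begin{equation}\label{expand}
E_\pm(t)=D(\Lambda)^{\pm j}\,E_\pm(\Lambda^{-2j}t)\,D(\Lambda)^{\mp j}.
\end{equation}
This writes $g$ as a product of $T=4(2j+1)$ matrices. We take them, from right to left, as the targets of the cells of the period. They all equal the identity where $\chi_m'=0$, so the two cases of the rule fit together smoothly. In the frame at the start of the next period, the state is $z'$.

Call the period $m$ a \emph{reset} if $\dist(x,Y^m)>6\rho_2$. Then $\chi_m=1$ near $x$, so $z'=\mathrm i$ whatever $z$ is. Each $X_i$ enters at most two of the sets $Y_c$, and $TJ=o(M)$. So Lemma \ref{sparse} and covariance give the following:
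\begin{equation}\label{few}
\begin{gathered}
\text{among the cells of any $12d+3$ consecutive periods,}\\
\text{at most $12d+2$ satisfy }\dist(x,Y_c)\le7\rho_2 .
\end{gathered}
\end{equation}
In particular, one of these periods is a reset.

We run the rule from the end of each reset to the end of the next one. We check below that the targets are admissible, so that \eqref{W} is defined. The pieces then match, and they give the unique bi-infinite trajectory obeying the rule.

\subsection{Admissibility and end of the proof}\label{est}
Define the \emph{size} of an $\HH$-valued function $z$ at $x$ as $2$ plus the sum of the norms of the $r$-jets of $z$ and $1/\operatorname{Im}z$ at $x$. If $z$ has size at most $\Xi$, and the $r$-jet of an $SL(2,\R)$-valued function $G$ is at most $\Xi$, then $G\cdot z$ has size at most $\Xi^{C}$. Here $C=C(r,d)$.

We claim that, at the start of any period with $x\in\supp\chi_m'$, the state $z$ has size at most $e^{C_1J}$, \emph{with $C_1$ independent of $j$}. Follow the trajectory from the end of the last reset, where the state in the frame is $\mathrm i$. Near $x$, three things can happen on the way.
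\begin{itemize}
\item A period with $x\in\supp\chi'$ replaces $z$ by $(1-\chi)z+\chi\,\mathrm i$, with $\chi$ tame. There are at most $12d+2$ such periods.
\item In the other periods, a cell with $\dist(x,Y_c)>2\rho_2$ has matrix exactly $\pm\mathrm{Id}$ in the frames. It does not change $z$.
\item By \eqref{few}, at most $12d+2$ cells remain. Their targets are the identity, so \eqref{Wsmall} holds for them. A maximal run of such cells begins and ends at locally constant control sites where the frames are defined. It contains $O(J)$ sites. So its matrix in the frames has $r$-jet at most $e^{CJ}$, with $C=C(A,r,d)$.
\end{itemize}
The number of operations that change $z$ is thus bounded in terms of $d$. For large $N$, each of them replaces a bound $\Xi$ on the size by at most $(e^J\Xi)^C$, with $C=C(A,r,d)$. This proves the claim.

It follows that the four coefficients in \eqref{word} have $r$-jets at most $e^{C_2J}$, with $C_2$ independent of $j$. Fix $j>C_2/\lambda$. If $\dist(x,Y^m)>4\rho_2$, then $\Lambda^{-2j}=e^{-j\lambda J}$ near $x$, so $\Lambda^{-2j}t$ in \eqref{expand} is tame. Otherwise $g=\mathrm{Id}$ near $x$, so $t\in\{0,\pm\chi_m'\}$, and $\Lambda^{-2j}t$ is again tame. The targets $D(\Lambda)^{\pm1}$ are admissible as well. By induction along the periods following a reset, all targets are admissible.

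Define $B'(x)=B(x)W_i(x)$ if $n_i(x)=0$ for some $i$, and $B'(x)=B(x)$ otherwise. Put $Z(x)=Z_0(x)$. By covariance and uniqueness, $B'$ and $Z$ are $\Z^d$-periodic, $B'(x+n\alpha)$ is the perturbed matrix at the site $n$, and $Z(x+n\alpha)=Z_n(x)$. So $Z$ is invariant.

Near any point, $B'$ and $Z$ are obtained from a reset by finitely many $C^r$ operations. The discontinuities of $n_i$ do no harm, because $W_i=\mathrm{Id}$ near them. So $B'$ and $Z$ are $C^r$. Finally, $\|B'-A\|_r\le C\rho$ by \eqref{Wsmall}. This proves Theorem \ref{conf}.\qed

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm1}}
Fix $r$. Theorems \ref{flat} and \ref{conf} give $B'$, arbitrarily close to $A$ in $C^r$, with an invariant section $Z\in C^r(\T^d,\HH)$. Let $C(x)$ be the upper triangular matrix with positive diagonal that maps $\mathrm i$ to $Z(x)$. Then $C(x+\alpha)^{-1}B'(x)C(x)$ takes values in $SO(2)$ and is homotopic to a constant. So it equals $R_{\vartheta(x)}$ for some $\vartheta\in C^r(\T^d,\R)$.

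Approximate $C$ and $\vartheta$ in $C^r$ by smooth maps $\tilde C$ and $\tilde\vartheta$. The smooth cocycle $\tilde C(x+\alpha)R_{\tilde\vartheta(x)}\tilde C(x)^{-1}$ is as close to $B'$ in $C^r$ as we wish. Since $\alpha$ is Diophantine, $\tilde\vartheta$ is smoothly cohomologous to its mean. So this cocycle is smoothly conjugate to a constant rotation. As $r$ is arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm2}}
Uniform hyperbolicity is an open condition. By Avila's theorem \cite{A}, cocycles with positive exponent are dense in $C^\infty(\T^d,SL(2,\R))$. In view of Theorem \ref{thm1}, it is enough to approximate a constant rotation $R_\vartheta$ by uniformly hyperbolic cocycles. After a small change of $\vartheta$ we have $\vartheta\equiv2\pi\langle n,\alpha\rangle \pmod{2\pi}$ for some $n\in\Z^d$. Then $R_{2\pi\langle n,x\rangle}$ conjugates $R_\vartheta$ to the identity, which is the limit of $D(e^\epsilon)$ as $\epsilon\to0$.\qed

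\subsection{Proof of Theorem \ref{thm3}}
We use the projection lemma of \cite{ABD}. Its proof is recalled in the Appendix.

\begin{Lemma}\label{proj}
Let $V$ be smooth, with $V\not\equiv E$. If $B^{(n)}\to S_E^V$ in $C^\infty$, then for large $n$ the cocycle $B^{(n)}$ is smoothly conjugate to $S_E^{V_n}$, where $V_n\to V$ in $C^\infty$.
\end{Lemma}

(1) Schr\"odinger cocycles are homotopic to constants. Theorem \ref{thm2} and Lemma \ref{proj} show that the open set $\{V:E\notin\Sigma_V\}$ is dense. Intersect these sets over all rational $E$. For generic $V$ the compact set $\Sigma_V$ then has empty interior. It has no isolated points \cite{DF}, so it is a Cantor set.

(2) We use the following theorem of Cai and Ge \cite{CG}, a finitely differentiable version of Eliasson's theorem \cite{E} which builds on \cite{CCYZ}. There is $k$ such that a cocycle sufficiently $C^k$-close to a given constant is reducible, by a continuous conjugacy on a finite cover of $\T^d$, provided that its fibered rotation number $\varrho$ is Diophantine with respect to $\alpha$. This means that $\|2\varrho-\langle n,\alpha\rangle\|_{\R/\Z}\ge c(1+|n|)^{-\tau}$ for some $c>0$ and all $n\in\Z^d$. The condition is invariant under conjugacy, and it holds for almost every $\varrho$. The constant to which the cocycle is reduced is then elliptic.

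Since $L(S_E^V)>0$, we have $V\not\equiv E$. Theorem \ref{thm1} and Lemma \ref{proj} give $V'$, arbitrarily close to $V$, such that $S_E^{V'}$ is smoothly conjugate to a constant rotation. In particular $E\in\Sigma_{V'}$. Choose a short open interval $I\ni E$ and a small neighborhood $\mathcal O$ of $V'$. For $W\in\mathcal O$ and $E'\in I$, the same conjugacy brings $S_{E'}^W$ into the range of the theorem just quoted. Shrinking $\mathcal O$, we also have $\Sigma_W\cap I\ne\emptyset$.

The integrated density of states $\mathcal N$ of $W$ is continuous and equals $1-2\varrho$ \cite{DF}. So the rotation number is Diophantine with respect to $\alpha$ for $d\mathcal N$-almost every $E'\in I$. At these energies all solutions of $H_{W,x}u=E'u$ are bounded, for every $x$. The measure $d\mathcal N$ is the average of the spectral measures. Hence, for almost every $x$, the spectral measures of $H_{W,x}$ in $I$ are carried by such energies. By subordinacy theory \cite{G,Si}, they are absolutely continuous in $I$.

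(3) For an open interval $I$, let $\mathcal O_I$ be the interior of $\{V:\Sigma_V^{ac}\cap I\ne\emptyset\}$. By (2), a potential with $L(S^V_E)>0$ for some $E\in\Sigma_V\cap I$ lies in the closure of $\mathcal O_I$. So it lies either in $\mathcal O_I$ or in the nowhere dense set $\partial\mathcal O_I$.

Suppose that $V$ has Anderson localization. An exponentially decaying eigenfunction forces exponential growth of the transfer matrices, so the exponent is positive at its eigenvalue by \eqref{upper}. Since $\Sigma_V^{ac}=\emptyset$, we get $V\in\partial\mathcal O_\R$. This proves the first assertion. The second holds for every $V$ outside the union of the sets $\partial\mathcal O_I$ over all intervals $I$ with rational endpoints.\qed

\section{Appendix: Proof of Lemma \ref{proj}}

Write $A=S_E^V$, and let $B$ be close to $A$. Choose an open ball $O$ such that $O$, $O+\alpha$ and $O+2\alpha$ have disjoint closures and $V\ne E$ on $\overline O+\alpha$. Choose concentric balls $O_m\Subset\dots\Subset O_0\Subset O$, with $m$ so large that the sets $O_m-l\alpha$, $0\le l\le m$, cover $\T^d$.

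Suppose that $B=e^YA$, where $Y$ vanishes outside $\bigcup_{l\le j}(\overline{O_j}-l\alpha)$ and $j\ge1$. Let $\chi$ be smooth, equal to $1$ on $\overline{O_j}-j\alpha$, and supported in $O_{j-1}-j\alpha$. Then $B$ is conjugate to
$$
e^{((1-\chi)Y)(x)}A(x)\,e^{(\chi Y)(x-\alpha)},
$$
which equals $A$ outside $\bigcup_{l\le j-1}(\overline{O_{j-1}}-l\alpha)$. After $m$ steps we may assume that $B=A$ outside $\overline{O_0}$.

For $x\in\overline O$, the lower right entry of $A_3(x)$ is $V(x+\alpha)-E\ne0$. By \eqref{three}, there is a unique potential $V'$, equal to $V$ outside $O\cup(O+\alpha)\cup(O+2\alpha)$, such that $A'=S_E^{V'}$ satisfies $A'_3=B_3$ on $O$. It is smooth, because it agrees with $V$ near the boundaries of the three balls. Define $C(x+l\alpha)=B_l(x)A'_l(x)^{-1}$ for $x\in O$ and $l=1,2$, and $C=\mathrm{Id}$ elsewhere. Then $C$ is smooth and conjugates $B$ to $A'$. All these operations are continuous in the $C^\infty$ topology, and they give $V'=V$ when $B=A$.\qed

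\end{document}
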